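\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorema}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tQ}{\widetilde{Q}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{Tori without conjugate points are completely integrable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a version of the Arnold--Liouville theorem for continuous invariant
Lagrangian graphs. If such graphs fill an open set in the phase space of a
Tonelli Hamiltonian or of a Finsler geodesic flow, then the base is
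diffeomorphic to a torus, and an open dense part of the set carries smooth
action-angle coordinates. In particular, in every dimension, Finsler metrics
and Tonelli Hamiltonians on tori without conjugate points are completely
integrable.
\end{abstract}

\maketitle

\section{Introduction}

Lerman and Shirokova \cite{LS} proved a conjecture of Toth and Zelditch
\cite{TZ}: a Riemannian metric on $\T^n=\R^n/\Z^n$ is flat if it is
\textbf{toric integrable}, that is, if its Hamiltonian is invariant under an
effective symplectic action of an $n$-torus on the punctured cotangent bundle
which commutes with dilations. They show that the action is free. A theorem of
Ma\~n\'e \cite{M} then rules out conjugate points, and the theorem of Burago
and Ivanov \cite{BI} gives flatness.

The last step fails outside Riemannian geometry, since tori carry many non-flat
Finsler metrics without conjugate points \cite{Bus,Z}. A long-standing problem
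asks whether the rest of the argument can be reversed. Does the absence of
conjugate points force integrability, and even smooth conjugacy to the geodesic
flow of a flat Finsler metric? See \cite{AABZ,NS} for discussions, and
\cite{ASZ}, where integrability is listed as open. What is known is that the
phase space has a \emph{continuous} foliation by invariant Lipschitz Lagrangian
graphs, and that KAM tori accumulate on the periodic leaves \cite{He,AABZ}. The
Arnold--Liouville theorem does not apply to such a foliation, and its
low-regularity versions \cite{AX} assume that the foliation is at least
Lipschitz. The goal of this paper is to produce smooth action-angle coordinates
with no transverse regularity at all.

Let $Q$ be a closed connected manifold of dimension $n\ge2$. We consider
$C^\infty$ Hamiltonians $H$ of two kinds:
\begin{enumerate}
\item \textbf{Tonelli Hamiltonians} on $P=T^*Q$, which are superlinear and have
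positive definite Hessian on each fiber;
\item \textbf{Finsler Hamiltonians} $H=\frac12(F^*)^2$ on
$P=T^*Q\smallsetminus Q$, where $F^*$ is dual to a strongly convex, not
necessarily reversible, Finsler metric.
\end{enumerate}
An \textbf{invariant graph} is the graph in $P$ of a continuous closed 1-form on
which $H$ is constant. Here closed means locally the differential of a $C^1$
function. Such a graph is preserved by the flow, and every Lipschitz Lagrangian
graph preserved by the flow is of this form. \textbf{Action-angle coordinates}
on an open set $W\subset P$ are given by a $C^\infty$ symplectomorphism
$\Psi:\T^n\times U\to W$, with $U\subset\R^n$ open, such that
$H\circ\Psi(\theta,c)=\alpha(c)$, the Hessian $\alpha''$ is positive definite,
and each torus $\Psi(\T^n\times\{c\})$ projects diffeomorphically onto $Q$.

\begin{theorema}\label{thmA}
Let $H$ be a Tonelli or Finsler Hamiltonian on $Q$. Suppose that a nonempty open
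set $\Omega\subset P$ is a union of invariant graphs. Then $Q$ is diffeomorphic
to $\T^n$, and there are action-angle coordinates on an open dense subset $W$ of
$\Omega$.
\end{theorema}

The graphs are not assumed to be disjoint or to vary continuously.

\begin{theorema}\label{thmB}
Let $H$ be a Tonelli Hamiltonian on $Q=\T^n$, or a Finsler Hamiltonian on a
manifold $Q$ with abelian fundamental group. Suppose that $H$ has no conjugate
points. Then:
\begin{enumerate}
\item $Q$ is diffeomorphic to $\T^n$, and there are action-angle coordinates on
an open dense subset $W$ of $\Omega=P$.
\item $H$ is completely integrable: there are Poisson commuting functions
$f_1=H,f_2,\dots,f_n\in C^\infty(P)$ whose differentials are independent on an
open dense set.
\item In the Finsler case $W$ is a cone, and translation of the angles commutes
with dilations. Thus $H$ is toric integrable on $W$.
\end{enumerate}
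\end{theorema}

Whether a graph belongs to $W$ can be decided from that graph alone, with no
arithmetic condition on its frequencies.

\begin{theorema}\label{thmC}
In Theorems~\ref{thmA} and~\ref{thmB} one can take $W$ to be the union of all
smooth invariant graphs in $\Omega$ on which the flow preserves some Riemannian
metric.
\end{theorema}

These results settle the integrability problem in the sense of Liouville. They
fall short of a smooth conjugacy on the whole phase space: we do not know
whether $\Omega\smallsetminus W$ is empty, or even whether it has measure zero.

The closest earlier work is that of Arcostanzo, Arnaud, Bolle and Zavidovique
\cite{AABZ}. On $\T^n$ they construct graphs filled with periodic orbits,
following Busemann \cite{Bus}, and use the Burago--Ivanov theorem to normalize
$H$ to second order along them. We use both ideas. The new points are that the
averaged metric determines $Q$, and that there are no gaps between the KAM tori
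near a periodic graph. For planar billiards, a regularity theorem for continuous
foliations near the boundary is announced in \cite{O}.

\subsection*{A note on notation}
We write $\phi_t$ for the flow of $H$, and $z_t=(x_t,p_t)$ for an orbit or for
its lift to the cotangent bundle of the universal cover $\tQ$. Deck
transformations are denoted by $\gamma$. Hamilton's equations are
$\dot x=\partial_pH$, $\dot p=-\partial_xH$. We put
$D_r=\T^n\times\{I\in\R^n\mid |I|\le r\}$. For a function $G$ on $D_r$, the $C^s$
norm is $\|G\|_s$, the coefficient of $e^{2\pi i k\cdot\theta}$ is $G_k(I)$, and
the average over $\theta$ is $\av G$.

\section{From invariant graphs to periodic graphs}

Let $L$ be the Lagrangian of $H$. For $x,y\in\tQ$ and $T>0$ let $A_T(x,y)$ be the
least action of a curve going from $x$ to $y$ in time $T$. This function is
invariant under deck transformations and satisfies
$A_{S+T}(x,z)\le A_S(x,y)+A_T(y,z)$.

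Let $\cM\subset P$ be the closed invariant set of points whose lifted orbits
minimize the action on every bounded interval. We use the following standard
facts (see \cite{CI,BCS}). An orbit in $\cM$ has no conjugate points. The
function $A_T$ is smooth near $(x_0,x_T)$, and there $\partial_1A_T=-p_0$ and
$\partial_2A_T=p_T$. Hence $-\partial_1\partial_2A_T$ is the inverse of
$\partial x_T/\partial p_0$.

\begin{lemma}\label{lem:min}
If a lifted orbit in $\cM$ satisfies $z_T=\gamma z_0$, then $x_0$ is a global
minimum of $x\mapsto A_T(x,\gamma x)$.
\end{lemma}

\begin{proof}
For every $x\in \tQ$ and $k\ge2$,
\begin{align*}
kA_T(x_0,\gamma x_0)&=A_{kT}(x_0,\gamma^kx_0)\\
&\le A_T(x_0,\gamma x)+(k-2)A_T(x,\gamma x)+A_T(x,\gamma x_0).
\end{align*}
Divide by $k$ and let $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem:close}
Let $\Omega\subset\cM$ be open in $P$. The points whose orbits return to their
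own fiber of $T^*Q$ are dense in $\Omega$.
\end{lemma}

\begin{proof}
Consider the orbits in $\cM$ whose energies lie in a fixed compact subset of
$H(P)$. For $T\ge3$ we have
\begin{align*}
A_T(\xi,\eta)&\le A_1(\xi,x_1)+A_{T-2}(x_1,x_{T-1})+A_1(x_{T-1},\eta),\\
A_T(\xi,\eta)&\ge A_{T+2}(x_{-1},x_{T+1})-A_1(x_{-1},\xi)-A_1(\eta,x_{T+1}),
\end{align*}
with equality at $(\xi,\eta)=(x_0,x_T)$. By compactness the Hessians of the
right-hand sides at this point are uniformly bounded. Hence so is the Hessian of
$A_T$; this is a form of Green's classical estimate. In particular
$\|(\partial x_T/\partial p_0)^{-1}\|\le C$, with $C$ independent of $T\ge3$.

By the Poincar\'e recurrence theorem, recurrent points are dense in $\Omega$.
Let $(x_0,p_0)$ be one, and let $B\subset\Omega$ be a small closed ball about
$p_0$ in its fiber. There are $T\ge3$ and $\gamma$ for which $x_T$ is as close to
$\gamma x_0$ as we wish. The time $T$ endpoint map $B\to\tQ$ is a local
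diffeomorphism whose inverse derivative is bounded by $C$. So a short path from
$x_T$ to $\gamma x_0$ lifts to a path in $B$. The orbit of its endpoint returns
to the fiber.
\end{proof}

A \textbf{periodic graph} is a smooth invariant graph on which $\phi_T=\id$ for
some $T>0$.

\begin{definition}
A nonempty open invariant set $\Omega\subset P$ is \textbf{admissible} if
\begin{itemize}
\item[(a)] $\Omega\subset\cM$;
\item[(b)] whenever $z\in\Omega$ and $\phi_T(z)$ lie in the same fiber of $T^*Q$,
they are equal;
\item[(c)] the periodic graphs contained in $\Omega$ have dense union in $\Omega$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:admA}
The set $\Omega$ of Theorem~\ref{thmA} is admissible.
\end{proposition}

\begin{proof}
Let $\Lambda$ be the graph of a continuous closed form $\zeta$, with $H=E$ on
$\Lambda$. Fenchel's inequality gives
\begin{equation}\label{eq:fenchel}
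L(x,v)\ge\zeta_x(v)-E,
\end{equation}
with equality exactly when $v=\partial_pH(x,\zeta_x)$. By Peano's theorem this
continuous vector field has an integral curve through each point. Since $\zeta$
is closed, \eqref{eq:fenchel} shows that these curves minimize the action in
$\tQ$. They are therefore projections of orbits, and these orbits lie in
$\Lambda$. Thus $\Lambda$ is preserved by the flow and $\Lambda\subset\cM$. This
proves (a) and (b).

By Lemma~\ref{lem:close} and (b), periodic points are dense in $\Omega$. It
remains to show that a graph $\Lambda\subset\Omega$ containing a $T$-periodic
orbit is a periodic graph. Let $Z\subset Q$ be the set of points over which the
orbit in $\Lambda$ is $T$-periodic. It is closed and nonempty.

Let $x_0\in Z$. The periodic orbit over $x_0$ has no conjugate points. By the
implicit function theorem, for each $x$ near $x_0$ there is a nearby orbit,
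depending smoothly on $x$, which goes from the fiber over $x$ to itself in time
$T$. It lies in $\Omega$, so it is periodic by (b). The differential of its
action with respect to $x$ is $p_T-p_0=0$. Hence its action equals that of the
orbit over $x_0$, which is $\oint\zeta-ET$. Since the two loops are homotopic,
equality holds in \eqref{eq:fenchel} along the new orbit. So this orbit lies in
$\Lambda$. Thus $Z$ is open and $\Lambda$ is smooth over $Z$. As $Q$ is
connected, $Z=Q$.
\end{proof}

\begin{proposition}\label{prop:admB}
Under the hypotheses of Theorem~\ref{thmB}, the set $\Omega=P$ is admissible.
\end{proposition}

\begin{proof}
A Tonelli Hamiltonian on $T^*\T^n$ without conjugate points has a continuous
foliation by Lipschitz Lagrangian flow-invariant graphs
\cite[Theorem~1]{AABZ}. So Proposition~\ref{prop:admA} applies in this case.

In the Finsler case, the Cartan--Hadamard argument \cite[Chapter~9]{BCS} shows
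that any two distinct points of $\tQ$ are joined by a unique geodesic. Hence
$\cM=P$. Fix $T>0$ and $\gamma\ne1$. Since $\pi_1(Q)$ is abelian, the smooth
function $a(x)=A_T(x,\gamma x)$ descends to $Q$. Its differential is
$\gamma^{-1}p_T-p_0$, so the orbit from a maximum point $x$ to $\gamma x$ is
periodic in $P$. By Lemma~\ref{lem:min} this maximum is a minimum, and $a$ is
constant. This proves (b).

It also shows that the points with $z_T=\gamma z_0$ form the graph of the smooth
1-form $\zeta_x=-\partial_1A_T(x,\gamma x)$, which descends to $Q$. This graph is
preserved by the flow. To see that $\zeta$ is closed, take a smooth loop $\xi$ in
$\tQ$ and put $\xi_i=\xi(i/k)$. Then
\[
ka=A_{kT}(\xi_0,\gamma^k\xi_0)\le\sum_{i=0}^{k-1}A_T(\xi_i,\gamma\xi_{i+1})
=ka+\oint_\xi\zeta+O(1/k).
\]
Thus $\oint_\xi\zeta\ge0$, and reversing $\xi$ gives equality. We have found a
periodic graph through each point whose orbit returns to its fiber, so (c)
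follows from Lemma~\ref{lem:close}.
\end{proof}

\section{From periodic graphs to action-angle coordinates}

Fix an admissible set $\Omega$. Let $\Lambda\subset\Omega$ be a smooth invariant
graph on which the flow preserves a Riemannian metric. Every periodic graph has
this property.

Translation along the fibers is symplectic and takes $\Lambda$ to the zero
section. After this translation and the subtraction of a constant,
\[
H(x,I)=\ell(x,I)+q(x,I)+O(|I|^3).
\]
Here $\ell=I(X_x)$, where $X$ is the vector field of the flow on
$\Lambda\simeq Q$, and $q$ is a positive definite quadratic form on each fiber.
The closure of the flow of $X$ in the isometry group is a compact torus $\Gamma$
acting smoothly on $Q$. Let $\psi_t$ be the flow of $\ell$, which is the
cotangent lift of the flow of $X$. The $\Gamma$-average $\bar q$ of $q$ is the
Hamiltonian of a Riemannian metric $\bar g$, for which $X$ is a Killing field.

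Put $H_\delta(x,J)=\delta^{-2}H(x,\delta J)$. Under $I=\delta J$, the time $t$
map of $H_\delta$ becomes $\phi_{t/\delta}$.

\begin{lemma}\label{lem:avg}
There are $\delta_j\to0$ and symplectic embeddings $\Phi_j$, defined on an
exhaustion of $T^*Q$, such that
\[
H_{\delta_j}\circ\Phi_j=\delta_j^{-1}\ell+\bar q+u_j,
\]
where $\Phi_j\to\id$ and $u_j\to0$ in $C^\infty$ on compact sets. Moreover, the
maps
\[
\Theta_j^t=\psi_{-t/\delta_j}\circ(\text{time $t$ map of }H_{\delta_j})
\]
converge to the flow of $\bar q$ in $C^1$ on compact sets, uniformly for bounded
$t$. If $\Lambda$ is a periodic graph, we can arrange that
$\psi_{1/\delta_j}=\id$.
\end{lemma}

\begin{proof}
For $R>0$ put
\[
q_R=\frac1R\int_0^Rq\circ\psi_t\,dt,\qquad
\chi_R=-\int_0^R\Big(1-\frac tR\Big)\,q\circ\psi_t\,dt .
\]
The derivative of $\chi_R$ along $\psi_t$ is $q-q_R$. So the derivative of $\ell$
along the flow $\Phi_R^t$ of $\chi_R$ is $q_R-q$. Since
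$H_\delta=\delta^{-1}\ell+q+O(\delta)$, we obtain
\[
H_\delta\circ\Phi_R^\delta=\delta^{-1}\ell+q_R+O(\delta)
\]
in every $C^s$ norm on compact sets, for fixed $R$. A dense one-parameter
subgroup of $\Gamma$ is equidistributed, so $q_R\to\bar q$ in $C^\infty$ on
compact sets. Take $\Phi_j=\Phi_j^{\delta_j}$, with $R=j$ and $\delta_j$
sufficiently small. In the periodic case choose $1/\delta_j$ to be a multiple of
the period.

The flow of $H_{\delta_j}\circ\Phi_j$ is $\psi_{t/\delta_j}\circ\Xi_j^t$, where
$\Xi_j^t$ is generated by the time-dependent Hamiltonian
$\bar q+u_j\circ\psi_{t/\delta_j}$. Therefore
\[
\Theta_j^t=(\psi_{-t/\delta_j}\circ\Phi_j\circ\psi_{t/\delta_j})
\circ\Xi_j^t\circ\Phi_j^{-1}.
\]
Because $\Gamma$ is compact, the first factor tends to the identity and
$u_j\circ\psi_{t/\delta_j}$ tends to zero, in $C^\infty$ on compact sets and
uniformly in $t$. The convergence of $\Theta_j^t$ follows.
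\end{proof}

We need the Burago--Ivanov theorem in the following form.

\begin{theorem}[Burago--Ivanov \cite{BI}, Lebedeva \cite{Le}]\label{thm:BI}
A closed Riemannian manifold without conjugate points whose fundamental group has
polynomial growth is flat.
\end{theorem}

\begin{proposition}\label{prop:flat}
The manifold $(Q,\bar g)$ is a flat torus.
\end{proposition}

\begin{proof}
We first show that $\bar g$ has no conjugate points. Let $V$ be the vertical
distribution. It is preserved by $\psi_t$, by the rescaling and by fiberwise
translations. The orbits in $\Omega$ have no conjugate points. So, at any given
point and for large $j$, the Lagrangian planes $d\Theta_j^t(V)$ are transverse to
$V$ for all $t$ in a given interval $(0,t_1]$.

Suppose a $\bar g$-geodesic has a conjugate time, and choose non-conjugate times
$0<t_0<t_1$ on either side of it. The limit of the paths $d\Theta_j^t(V)$,
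$t_0\le t\le t_1$, has nonzero Maslov index relative to $V$, since this index
counts conjugate points \cite{Du}. The index is unchanged under small
perturbations, which contradicts transversality.

Now suppose that $\Lambda$ is a periodic graph; one exists by (c). Let $(x,J)$ be
the initial condition of a $\bar g$-geodesic which returns to $x$ at time $1$.
The maps $\Theta_j^1$ are the time one maps of $H_{\delta_j}$. Since $\bar g$ has
no conjugate points, the inverse function theorem gives $J_j\to J$ such that
$\Theta_j^1(x,J_j)$ lies over $x$. By (b), $\Theta_j^1(x,J_j)=(x,J_j)$. Passing
to the limit, we see that every geodesic loop of $\bar g$ is a closed geodesic.

For $\gamma\neq1$ the displacement function $x\mapsto d_{\bar g}(x,\gamma x)$ on
$\tQ$ is smooth, and by the first variation formula it is constant. Hence all
conjugates of $\gamma$ move a given point by the same distance, and $\gamma$ has
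only finitely many conjugates. Applying this to a finite set of generators, we
find that the center of $\pi_1(Q)$ has finite index. By Theorem~\ref{thm:BI},
$\bar g$ is flat. An isometry of Euclidean space with constant displacement is a
translation. So $(Q,\bar g)$ is a flat torus.

In particular $Q$ is diffeomorphic to $\T^n$. For an arbitrary $\Lambda$, the
metric $\bar g$ is then a metric on $\T^n$ without conjugate points, and
Theorem~\ref{thm:BI} applies again.
\end{proof}

Choose coordinates $\theta\in\T^n$ in which $\bar g$ is constant. The Killing
field $X$ is then constant too, and Lemma~\ref{lem:avg} exhibits $H$ near
$\Lambda$ as a small perturbation of an integrable system. A general perturbation
destroys resonant tori. The next property prevents this.

\begin{definition}
A Hamiltonian $H$ on an exact symplectic manifold $(Y,d\lambda)$ has
\textbf{simple action spectrum} if, for every $T>0$, any two $T$-periodic orbits
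which are freely homotopic in $Y$ have the same action $\oint(\lambda-H\,dt)$.
\end{definition}

The property does not depend on the primitive $\lambda$. It passes to open
subsets, and it is preserved by symplectic changes of variables and by the
rescaling $H\mapsto H_\delta$. By Lemma~\ref{lem:min}, our Hamiltonian has simple
action spectrum on $\Omega$.

\begin{theorema}\label{thmD}
Let $s_0=160(n+5)$. For all $M\ge1$ and $\eta>0$ there is $\epsilon>0$ with the
following property. Let $a\in\R^n$ be arbitrary, and let $G\in C^\infty(D_2)$
satisfy
\[
\|G\|_{s_0}\le M,\qquad \av G''\ge M^{-1},\qquad \|G-\av G\|_2\le\epsilon .
\]
Suppose that $H=a\cdot I+G$ has simple action spectrum on the interior of $D_2$.
Then there is a $C^\infty$ symplectic embedding $\Psi:D_1\to D_2$ such that
$\|\Psi-\id\|_1\le\eta$ and $H\circ\Psi=h(I)$, with $h''$ positive definite.
\end{theorema}

It matters that $\epsilon$ is independent of $a$, since in our application
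$a=X/\delta_j$.

\begin{proof}[Proof of Theorems~\ref{thmA}--\ref{thmC}, assuming
Theorem~\ref{thmD}]
By Propositions~\ref{prop:admA} and~\ref{prop:admB}, the set $\Omega$ is
admissible. By Proposition~\ref{prop:flat} we may identify $Q$ with $\T^n$. Call
a system of action-angle coordinates on an open subset of $\Omega$ a
\emph{chart}, and let $W$ be the union of the images of all charts.

Let $\Lambda$ be as above. For large $j$, Theorem~\ref{thmD} applies to
$H_{\delta_j}\circ\Phi_j$, with $G=\bar q+u_j$ and with $\eta$ small. The map
$\Phi_j\circ\Psi$ is $C^1$-close to the identity. So it takes the tori
$\T^n\times\{I\}$ to graphs, and it maps the interior of $D_1$ onto a
neighborhood of the zero section. Undoing the rescaling, we get a chart whose
image contains $\Lambda$. Conversely, the flow on each torus of a chart is
linear. Thus $W$ is the set described in Theorem~\ref{thmC}. It is open, and it
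is dense in $\Omega$ by (c).

\smallskip\emph{Gluing the charts.}
Suppose that tori of two charts meet at a point $z$. Since the frequency map is a
local diffeomorphism, $z$ is a limit of points $z'$ whose orbits are dense in
their tori of the first chart. Such a torus is contained in the torus of the
second chart through $z'$, and hence equals it. Letting $z'\to z$, we see that
the two tori through $z$ coincide.

So $W$ is partitioned into graphs of smooth closed 1-forms. Two such graphs with
the same cohomology class $c\in\R^n$ intersect, and are therefore equal. In a
chart, the periods of the Liouville form on the tori are the action variables up
to constants, so $c$ is an invertible affine function of the actions. It follows
that the classes form an open set $U$, and that the graphs are the images of
$\T^n\times\{c\}$ under a diffeomorphism $(x,c)\mapsto(x,p(x,c))$ from
$\T^n\times U$ to $W$.

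Define $S$ on $\R^n\times U$ by $\partial_xS=p(x,c)$ and $S(0,c)=0$, and put
$\theta=\partial_cS$. The function $S-c\cdot x$ is periodic in $x$, and the
matrix $\partial_x\partial_cS$ is invertible. Hence $x\mapsto\theta(x,c)$ is a
local diffeomorphism of $\T^n$ homotopic to the identity, and so a
diffeomorphism. Thus $(\theta,c)$ are action-angle coordinates on all of $W$.
This proves Theorems~\ref{thmA} and~\ref{thmC}, and part (1) of
Theorem~\ref{thmB}.

\smallskip\emph{Dilations.}
In the Finsler case of Theorem~\ref{thmB}, dilations permute the graphs described
in Theorem~\ref{thmC}. Hence $U$ is a cone and $S(x,tc)=tS(x,c)$ for $t>0$. So
dilations act by $(\theta,c)\mapsto(\theta,tc)$, which proves (3).

\smallskip\emph{The integrals.}
The critical points of $\alpha$ are isolated. Near any other point of $U$ there
are coordinates $y_1=\alpha,y_2,\dots,y_n$. Choose a maximal disjoint family of
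open cubes $B_j$ in such coordinates, each with compact closure in its coordinate
domain and with $y_2=\dots=y_n=0$ at its center. The family is countable and its
union is dense in $U$.

Let $\beta_j$ be a smooth function on $U$ which vanishes outside $B_j$, and is
positive and real analytic in $y$ on $B_j$. For $2\le i\le n$ put
\[
f_i=\sum_j\epsilon_j\,(\beta_jy_i)\circ c .
\]
Each term is smooth and compactly supported in $W$. So the series converges in
$C^\infty(P)$ if the constants $\epsilon_j>0$ are small enough. The functions
$H,f_2,\dots,f_n$ commute on $W$, hence everywhere. On $B_j$ their Jacobian with
respect to $y$ is analytic and is nonzero at the center. It is therefore nonzero
on an open dense subset of $B_j$. This proves (2).
\end{proof}

\section{Proof of Theorem~\ref{thmD}}

We use an iteration of Nash--Moser type \cite{Mo} in which no frequencies are
discarded. It goes back to Poincar\'e that resonant Fourier coefficients obstruct
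integrability. We show that a simple action spectrum makes these coefficients so
small that they can be left for the next step.

For $1\le r\le2$ and $N\ge1$ there are linear smoothing operators $S_N$ on
$C^\infty(D_r)$ which commute with translations in $\theta$, retain only Fourier
modes with $|k|\le N$, and satisfy
\begin{equation}\label{eq:smooth}
\|S_NF\|_s\le C_sN^{s-t}\|F\|_t,\qquad
\|F-S_NF\|_t\le C_sN^{t-s}\|F\|_s
\end{equation}
for integers $0\le t\le s$, uniformly in $r$. To construct them, apply a Seeley
extension operator in $I$, and then a Fourier multiplier which equals $1$ on the
ball of radius $N/2$ and vanishes outside the ball of radius $N$.

Below, $C$ depends only on $n$ and $M$, and $C_s$ may also depend on $s$. We
write $F=O_N(\mu)$ if $\|F\|_s\le C_s\mu N^s$ for all $s\ge0$. After the
variables are multiplied by $N$, this is an ordinary $C^\infty$ bound. So it is
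preserved by composition with maps whose differentials are $O_N(1)$, and products
behave in the obvious way. Put $b=24(n+5)$.

\begin{proposition}\label{prop:step}
Let $N$ be sufficiently large in terms of $n$ and $M$. Let $1+3/N\le r\le2$ and
$0<\delta\le N^{-b}$. Suppose that $H=a\cdot I+G$ has simple action spectrum on
the interior of $D_r$, and that
\begin{equation}\label{eq:hyp}
\begin{gathered}
\|G\|_2\le2M,\qquad\av G''\ge(2M)^{-1},\\
\|G-\av G\|_2+\|G-S_NG\|_2\le\delta .
\end{gathered}
\end{equation}
Then there is a symplectic embedding $\Phi:D_{r-3/N}\to D_r$ with
$\Phi-\id=O_N(\delta N^{n+2})$ such that $H\circ\Phi=a\cdot I+\av{S_NG}+R$, where
\begin{equation}\label{eq:R}
\begin{aligned}
\|R\|_0&\le CN^{n+1}\big(\delta^{4/3}+\|G-S_NG\|_0\big),\\
\|R\|_s&\le C_s\big(\|G\|_s+N^s\big).
\end{aligned}
\end{equation}
\end{proposition}

Before the proof we fix notation. Put
\[
h=a\cdot I+\av{S_NG},\qquad f=H-h,\qquad g=S_N(G-\av G),\qquad\omega=\nabla h .
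\]
Then $\|f\|_2\le\delta$, $g=O_N(\delta)$ and $f-g=G-S_NG$. Also $h''=O_N(1)$ and
$h''\ge(3M)^{-1}$. Hence $\omega$ is a diffeomorphism onto its image, and the
differential of its inverse is $O_N(1)$. The image under $\omega$ of a ball of
radius $\rho$ about $I$ contains the ball of radius $\rho/(3M)$ about
$\omega(I)$. None of these bounds involves $a$.

\begin{lemma}\label{lem:res}
If $0<|k|\le N$, $|I|\le r-1/N$ and $k\cdot\omega(I)=0$, then
$|f_k(I)|\le CN\delta^{4/3}$.
\end{lemma}

\begin{proof}
Put $T=\delta^{-1/3}$, so that $T\ge N^3$ and $\delta T^2=\delta^{1/3}$ is small.
The hyperplane $k^\perp$ is spanned by the integer vectors $k_ie_j-k_je_i$, which
have length at most $N$. So there is $m\in\Z^n$ with $k\cdot m=0$ and
$|m/T-\omega(I)|\le nN/T$. Hence $m/T=\omega(I_*)$ for some $I_*$ with
$|I_*-I|\le CN/T$.

We construct periodic orbits of class $m$ as in \cite{BK}. Let $B$ be the closed
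ball of radius $1/(4N)$ about $I_*$. An orbit $(\theta(t),I(t))$ starting at
$(\theta_0,I_0)$ with $I_0\in B$ satisfies $|I(t)-I_0|\le C\delta T$ on $[0,T]$.
It therefore stays in the interior of $D_r$. The linearized equations along it
have the form
\[
\dot\xi=h''(I(t))\,\upsilon+O(\delta)(|\xi|+|\upsilon|),\qquad
\dot\upsilon=O(\delta)(|\xi|+|\upsilon|).
\]
For $\xi(0)=0$ and $\upsilon(0)=\upsilon_0$ they give
$|\xi(t)|\le CT|\upsilon_0|$ and
$|\upsilon(t)-\upsilon_0|\le C\delta T^2|\upsilon_0|$ on $[0,T]$. Consequently
\[
\xi(T)\cdot\upsilon_0\ge T\Big(\frac1{3M}-C\delta T^2\Big)|\upsilon_0|^2
\ge\frac T{4M}|\upsilon_0|^2 .
\]
Thus, with $\theta$ lifted to $\R^n$, the map
$I_0\mapsto(\theta(T)-\theta_0-m)/T$ is strongly monotone on $B$ with constant
$1/(4M)$. Its value at $I_*$ has norm at most $C\delta T$. So it has a unique
zero in $B$, which lies within $C\delta T$ of $I_*$ and depends smoothly on
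$\theta_0\in\T^n$.

Let $\mathcal A(\theta_0)$ be the action over $[0,T]$ of the corresponding orbit.
Then $\nabla\mathcal A=I(T)-I(0)$. At a maximum and at a minimum of $\mathcal A$
we therefore get $T$-periodic orbits of class $m$. Since the action spectrum is
simple, $\mathcal A$ is constant. Hence, for every $\theta_0$,
\[
\int_0^T\partial_\theta f(\theta(t),I(t))\,dt=I(0)-I(T)=0 .
\]
The orbit stays within $C\delta T^2$ of $(\theta_0+tm/T,I_*)$, and
$\|f\|_2\le\delta$. Therefore
\[
\Big|\frac1T\int_0^T\partial_\theta f(\theta_0+tm/T,I_*)\,dt\Big|
\le C\delta^2T^2=C\delta^{4/3}.
\]
Take the $k$-th Fourier coefficient in $\theta_0$. Since $k\cdot m=0$, we obtain
$|f_k(I_*)|\le C\delta^{4/3}$. Finally,
$|f_k(I)-f_k(I_*)|\le C\delta N/T=CN\delta^{4/3}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Put $\rho=1/(6MN)$. Choose an even function $\kappa=O_N(1)$ on $\R$, with values
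in $[0,1]$, which is supported in $(-\rho,\rho)$ and equals $1$ on
$[-\rho/2,\rho/2]$. Fix $k$ with $0<|k|\le N$, and put $\nu=k/|k|$ and
$\hat g=g_k\circ\omega^{-1}$. For $|I|\le r-2/N$ write
\[
y=\omega(I),\qquad t=y\cdot\nu,\qquad y'=y-t\nu .
\]
If $|t|<\rho$, then the segment from $y'$ to $y$ lies in
$\omega(\{|I|\le r-1/N\})$. So we may define $v_k=\kappa(t)\hat g(y')$ and
\[
K_k=\frac1{2\pi i|k|}\Big(\frac{1-\kappa(t)}t\,\hat g(y)
+\kappa(t)\int_0^1\partial_\nu\hat g(y'+\lambda t\nu)\,d\lambda\Big).
\]
These are smooth functions of $I$, and they satisfy
\[
2\pi i\,(k\cdot\omega)K_k=g_k-v_k,\qquad K_k=O_N(\delta N),\qquad v_k=O_N(\delta).
\]
Since $k\cdot y'=0$, Lemma~\ref{lem:res} gives
$|v_k|\le CN\delta^{4/3}+\|G-S_NG\|_0$.

Let $K$ and $v$ be the trigonometric polynomials in $\theta$ with these
coefficients. They are real. On $D_{r-2/N}$ we have
\begin{gather*}
\omega\cdot\partial_\theta K=g-v,\qquad K=O_N(\delta N^{n+1}),\qquad
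v=O_N(\delta N^n),\\
\|v\|_0\le CN^{n+1}\big(\delta^{4/3}+\|G-S_NG\|_0\big).
\end{gather*}

The Hamiltonian vector field of $K$ is $O_N(\delta N^{n+2})$, and
$\delta N^{n+3}\le1/N$. Hence for $0\le t\le1$ its flow $\Phi^t$ maps $D_{r-3/N}$
into $D_{r-2/N}$, and $\Phi^t-\id=O_N(\delta N^{n+2})$. Put $\Phi=\Phi^1$. Since
$\frac d{dt}h\circ\Phi^t=-(g-v)\circ\Phi^t$, we have $H\circ\Phi=h+R$ with
\[
R=(G-S_NG)\circ\Phi+\int_0^1\big(g\circ\Phi-g\circ\Phi^t+v\circ\Phi^t\big)\,dt .
\]
Now $|g\circ\Phi-g\circ\Phi^t|\le C\delta^2N^{n+2}\le CN^{n+1}\delta^{4/3}$,
which gives the first estimate in \eqref{eq:R}. For the second, the integral is
$O_N(1)$, and the chain rule and \eqref{eq:smooth} give
\[
\|(G-S_NG)\circ\Phi\|_s\le C_s\sum_{i=0}^sN^{s-i}\|G-S_NG\|_i\le C_s\|G\|_s .
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $N_0$ be large in terms of $n$, $M$ and $\eta$. Put
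\[
N_{j+1}=N_j^{5/4},\qquad r_0=2,\qquad r_{j+1}=r_j-3/N_j ,
\]
so that $r_j>1$ for all $j$. Let $\delta_0=N_0^{-b}$ and $\epsilon=\delta_0/2$.
By \eqref{eq:smooth}, the function $G^0=G$ satisfies \eqref{eq:hyp} with $N=N_0$
and $\delta=\delta_0$.

Suppose that Proposition~\ref{prop:step} applies to $G^j$ with parameters
$N_j,r_j,\delta_j$, and produces $\Phi_j$ and $R_j$. Put
\begin{align*}
G^{j+1}&=\av{S_{N_j}G^j}+R_j,\\
\delta_{j+1}&=2\|R_j\|_2+\|G^{j+1}-S_{N_{j+1}}G^{j+1}\|_2+e^{-N_j}.
\end{align*}
The new Hamiltonian $a\cdot I+G^{j+1}$ has simple action spectrum. It satisfies
the last inequality of \eqref{eq:hyp} with $N=N_{j+1}$ and $\delta=\delta_{j+1}$.
We also have
\begin{equation}\label{eq:norms}
\|G^{j+1}-G^j\|_2\le\delta_j+\delta_{j+1},\qquad
\|G^{j+1}\|_s\le C_s\big(\|G^j\|_s+N_j^s\big).
\end{equation}
By \eqref{eq:smooth}, for $s\ge2$,
\[
\|R_j\|_2\le C_s\big(N_{j+1}^2\|R_j\|_0+N_{j+1}^{2-s}\|R_j\|_s\big).
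\]
Combining this with \eqref{eq:R} and \eqref{eq:norms}, we get
\begin{equation}\label{eq:delta}
\delta_{j+1}\le C_s\big(N_j^{n+4}\delta_j^{4/3}
+N_j^{n+4-s}\|G^j\|_s+N_j^{3-s/4}\big).
\end{equation}

\smallskip\emph{The iteration continues indefinitely.}
We claim that
\[
\delta_j\le N_j^{-b},\qquad \|G^j\|_{s_0}\le2C_{s_0}N_j^{4s_0/5},
\]
where $C_{s_0}\ge1$ is the constant in \eqref{eq:norms}. This is true for $j=0$.
Assume it up to index $j$. Then $\|G^j\|_{s_0}\le N_j^{s_0}$, so \eqref{eq:norms}
gives the second bound for $j+1$. Since $4b/3=s_0/5=32(n+5)$, inequality
\eqref{eq:delta} with $s=s_0$ gives
\[
\delta_{j+1}\le CN_j^{n+4-32(n+5)}\le N_j^{-30(n+5)}=N_{j+1}^{-b}.
\]
The first two inequalities of \eqref{eq:hyp} persist by \eqref{eq:norms}, because
$\sum N_j^{-b}$ is small. This proves the claim.

\smallskip\emph{The errors decay faster than every power of $N_j$.}
Fix $s\ge2$. By \eqref{eq:norms}, the numbers $w_j=N_j^{-s}\|G^j\|_s$ satisfy
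$w_{j+1}\le C_sN_j^{-s/4}(w_j+1)$, so they are bounded. Using \eqref{eq:norms}
again, we find that $N_j^{-4s/5}\|G^j\|_s$ is bounded.

Write $\delta_j=N_j^{-b_j}$, so that $b_j\ge24(n+5)$. For large $j$, inequality
\eqref{eq:delta} yields
\[
b_{j+1}\ge\tfrac45\min\big(\tfrac43b_j-n-5,\ \tfrac s5-n-5\big)
\ge\min\big(\tfrac{31}{30}b_j,\ \tfrac45(\tfrac s5-n-5)\big).
\]
Since $s$ is arbitrary, $b_j\to\infty$.

\smallskip\emph{Convergence.}
We have $\|\Phi_j-\id\|_s\le C_s\delta_jN_j^{n+2+s}$, which is summable for every
$s$. Hence the compositions $\Phi_0\circ\dots\circ\Phi_j$ are bounded in every
$C^s(D_1)$ and converge uniformly. So they converge in $C^\infty$ to a symplectic
map $\Psi$. It satisfies
\[
\|\Psi-\id\|_1\le C\sum_jN_j^{n+3-b}.
\]
For large $N_0$ this is less than $\eta$, and $\Psi$ is an embedding. By
\eqref{eq:hyp} and \eqref{eq:norms}, the functions $G^j$ converge in $C^2(D_1)$
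to a function of $I$ alone, whose Hessian is at least $(2M)^{-1}$. Therefore
$H\circ\Psi=h(I)$ with $h''$ positive definite.
\end{proof}

Theorem~\ref{thmD} is now established, and with it
Theorems~\ref{thmA}--\ref{thmC}.

\end{document}
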